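\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Compact components of the moduli space]{Compact components in the moduli space of triply periodic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

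\keywords{Triply periodic minimal surfaces, moduli space}
\subjclass[2020]{Primary 53A10}

\begin{abstract}
We prove that the moduli space of embedded triply periodic minimal surfaces of genus $g$ is disconnected for every large $g$, although the lattice is free to vary. In fact, it has exponentially many compact connected components. The surfaces in these components cannot be deformed to a degenerate limit, to a symmetric surface, or to their own mirror images. The proof reduces the period problem for stacks of catenoidal necks to an exact three-term recursion, in which we find the area-preserving H\'enon map.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, a triply periodic minimal surface (TPMS) of genus $g\ge3$ is a pair $(M,\Lambda)$, where $\Lambda\subset\R^3$ is a lattice and $M/\Lambda$ is a closed, connected, orientable, embedded minimal surface of genus $g$ in $\R^3/\Lambda$. Let $\cM_g$ be the space of such pairs up to orientation-preserving similarities, with the topology of smooth convergence of surfaces and lattices. It is a Hausdorff space, and it is non-empty for every $g \ge 3$~\cite{karcher,traizet}. Near a non-degenerate surface it is a 5-manifold, parameterized by the shape of the lattice~\cite{kps}.

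Much of the work on TPMSs consists in joining known examples to each other and to degenerate limits. Meeks~\cite{meeks} found a connected 5-parameter family in $\cM_3$, which does not contain the gyroid or the Lidinoid. Chen~\cite{chen} proved that these two chiral surfaces nevertheless deform into Meeks' family in one direction, and to saddle towers in the other. Chen and Weber~\cite{cw1,cw2} attached two more families to Meeks' family, and conjectured that its complement in $\cM_3$ is connected. In genus four, a chiral family that runs between two degenerate limits was recently constructed in~\cite{cmssm}.

\medskip

These results suggest two questions. Is $\cM_g$ connected? If not, does every component at least reach a degenerate limit? The second question is central for classification. Uniqueness theorems for singly and doubly periodic surfaces, such as~\cite{mpr,prt}, were proved by deforming an arbitrary surface to a degenerate limit and recognizing it there. As far as we know, no $\cM_g$ has been shown to be disconnected or to have a compact component.

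We answer both questions in the negative for all large genera.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there is a number $g_0$ such that, for every $g\ge g_0$, the space $\cM_g$ has at least $2^{g-g_0}$ compact connected components with the following properties:
\begin{itemize}
\item A surface $(M,\Lambda)$ in such a component has no symmetry other than the translations in $\Lambda$, and its mirror image lies in a different component.
\item Up to similarities, the lattices of any two surfaces in the same component are related by a linear map within distance $\delta$ of the identity.
\end{itemize}
\end{theorem}

So these TPMSs never degenerate, and they cannot be strained by more than a tiny amount along any path of minimal surfaces. In particular, continuation from degenerate limits and from symmetric examples cannot find all TPMSs.

\medskip

Here is an outline of the proof.

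Our surfaces are stacks of almost flat sheets joined by catenoidal necks. Such stacks were constructed by Traizet~\cite{traizet} and by Chen and Traizet~\cite{ct}. In the limit of small necks, the offset between two consecutive necks solves an equation $Z(q)=F$, where $Z$ is the Hecke form studied in~\cite{lw,be}. It is proved in~\cite{ct} that any word in the non-degenerate solutions of this equation gives a family of surfaces. These families reach the degenerate limit by construction.

We use two non-degenerate solutions and a \emph{fold}, where two solutions collide. A sheet near the fold exists only on one side of a wall in the 5-dimensional parameter space. The wall moves very slightly when distant letters of the word are changed. We find five words whose walls cross in a tiny box, at a positive neck size. Next, a row of equally spaced folds obeys a rescaled H\'enon map. We use this to trap the parameter between two opposite walls, very close to the original one. A word with five such traps confines the parameter to the box, and the rest of the word is arbitrary.

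Several ideas are borrowed from dynamics, although we use no theorem from there. They are the anti-integrable limit~\cite{aa}, rescaling to the H\'enon map near a tangency (see~\cite{dgg}), folds of opposite orientations~\cite{kky,dms}, ratios of exponents as moduli~\cite{palis}, and closed branches of multi-pulse solutions in 1-parameter problems~\cite{bh,bramburger}.

\medskip

In Section~\ref{sec:weierstrass}, we encode the Weierstrass data of a stack in a three-term recursion. In Section~\ref{sec:period}, we reduce the period problem to one real equation for each fold, and show that the solutions fill an open subset of $\cM_g$. Section~\ref{sec:interaction} studies the interaction between distant sheets. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and discussed in Section~\ref{sec:discuss}. Two explicit asymptotic computations are left to the Appendices.

\section{Weierstrass parameterization}\label{sec:weierstrass}

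A minimal surface with Gauss map $G$ and height differential $dh$ is parameterized by
\[
\re\int\Big(\frac12\big(\frac1G-G\big),\frac i2\big(\frac1G+G\big),1\Big)dh
=\Big(\frac12\overline{\int\frac{dh}G}-\frac12\int G\,dh,\ \re\int dh\Big)\in\C\times\R .
\]
The flux of a closed curve is the imaginary part of the first integral. Reversing the orientation replaces $(G,dh)$ by $(-1/\overline G,\overline{dh})$.

\subsection{Sheets and necks}

Cut the surface along the curves $|G|=1$, which we call \emph{necks}. The pieces are called \emph{sheets}, and we orient each of them so that $|G|\le1$.

Let $t>0$ be small and put
\[
G=tx,\qquad \eps=t^2 .
\]
We consider chains of sheets $\Sigma_k$, $k\in\Z$, that are double covers of the unit disk with four simple branch points. So $\Sigma_k$ is the part $|x|\le1/t$ of the Riemann surface of $\sqrt{p_k(x)}$, where $p_k$ is a monic quartic. The roots of $p_k$ will stay in a fixed disk $|x|<R/2$. Outside this disk, let $S_k=\sqrt{p_k/x^4}=1+O(1/x)$. The \emph{upper} neck of $\Sigma_k$ is the one where $\sqrt{p_k}=x^2S_k$. It is glued to the \emph{lower} neck of $\Sigma_{k+1}$.

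Write $dh=\pm\rho_k^\pm(x)\,dG/G$ near the upper and the lower neck, respectively. For a Laurent series $\rho$, let $[\rho]_j$ be the coefficient of $x^j$, and let
\[
\rho^*(x)=\overline{\rho\big(-1/(\eps\bar x)\big)} .
\]

\begin{lemma}\label{lem:recursion}
The functions $\rho_k^\pm$ come from holomorphic forms $dh/G$ on the sheets that match along the necks, and the necks are closed curves of flux $(0,0,2\pi)$, if and only if
\begin{equation}\label{eq:recursion}
\rho_k^\pm=1+f_k+f_{k\pm1}^*,\qquad 1+f_k+b_k=\frac{U_k}{S_k},\qquad b_k:=\frac{f_{k-1}^*+f_{k+1}^*}2,
\end{equation}
where $f_k=O(x^{-2})$ is holomorphic on $|x|>R$ and $U_k$ is holomorphic on $|x|\le1/t$.
\end{lemma}

\begin{proof}
A suitably oriented neck is closed with the given flux exactly when $[\rho]_0=1$ and $[\rho]_{\pm1}=0$. By the rule for reversing the orientation, the data match exactly when $\rho_{k+1}^-=(\rho_k^+)^*$. The holomorphic forms on $\Sigma_k$ are
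\[
dh/G=t^{-1}\big(P_k+U_k/\sqrt{p_k}\big)dx
\]
with $P_k$ and $U_k$ holomorphic on the disk, and then $\rho_k^\pm=U_k/S_k\pm x^2P_k$. Hence $\rho_k^+$ and $\rho_k^-$ have the same negative part $f_k$. By matching, their positive parts are $f^*_{k\pm1}$. Averaging gives the second equation. For the converse, define $P_k$ by $2x^2P_k=f^*_{k+1}-f^*_{k-1}$.
\end{proof}

\subsection{An explicit solution on one sheet}

We work in the Banach algebra of Laurent series with the norm $\sum_j|[\rho]_j|R^j$. Let $\cF$ and $\mathcal B$ be the closed subspaces spanned by the powers $j\le-2$ and $j\ge2$, and write $a(f)=[f]_{-2}$. Then
\begin{equation}\label{eq:K}
b_k=\eps^2K_\eps(f_{k-1}+f_{k+1}),\qquad K_\eps f=\frac12\sum_{j\ge2}(-\eps)^{j-2}\,\overline{[f]_{-j}}\,x^j .
\end{equation}
The real-linear operator $K_\eps\colon\cF\to\mathcal B$ equals $K_0+O(\eps)$, where $K_0f=\frac12\overline{a(f)}x^2$.

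Given $p$ and $b\in\mathcal B$, consider the equation $S(1+f+b)=U$. As $Sf$ has only negative powers, $U$ must be the non-negative part of $S(1+b)$. The resulting $f=U/S-1-b$ belongs to $\cF$ if and only if
\begin{equation}\label{eq:residue}
[S(1+b)]_{-1}=0 .
\end{equation}
Thus $U$ and $f$ are analytic functions of $(p,b)$. For $b=0$ we get $U=1$ and $f=1/S-1$. We will only use quartics near three fixed ones, and we take $R$ so large that $\|f\|<1/10$ for these.

\section{Period conditions}\label{sec:period}

Let $\lambda=(\tau,F)$ with $\im\tau>0$ and $F\in\C$, and let $(\omega_1,\omega_2)=(1,\tau)$. We ask that every sheet has the periods
\[
V_j=\Big(\frac{\overline{\omega_j}}{2t},\,-\re(F\omega_j)\Big),\qquad j=1,2,
\]
along cycles $\alpha_1,\alpha_2$ in $|x|<R$ that form a homology basis of the torus of $\sqrt p$. Our five real parameters are $(\lambda,t)$. The term $P\,dx$ has no periods. So with $\phi=U\,dx/\sqrt p$, the conditions are
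\begin{align}
\int_{\alpha_j}\phi-\eps\,\overline{\int_{\alpha_j}x^2\phi}&=\omega_j,\label{eq:horizontal}\\
\re\int_{\alpha_j}x\phi&=-\re(F\omega_j).\label{eq:vertical}
\end{align}

\subsection{The Hecke form}

Let $\wp$ and $\zeta$ be the Weierstrass functions of $\Z+\tau\Z$. Put $\eta_1=2\zeta(1/2)$ and $\beta=\pi/\im\tau$. The quasi-period of $\zeta$ along $\omega$ is $\eta(\omega)=(\eta_1-\beta)\omega+\beta\bar\omega$. The Hecke form is
\[
Z(q)=\zeta(q)-(\eta_1-\beta)q-\beta\bar q .
\]
Its differential is $-H_q$, where
\[
H_qz=u(q)z+\beta\bar z,\qquad u(q)=\wp(q)+\eta_1-\beta .
\]
So $H_q$ is singular exactly when $|u(q)|=\beta$.

The elliptic function $x(z)=\zeta(z+q)-\zeta(z)-\zeta(q)$ satisfies $x'^2=p(x)$ with
\begin{equation}\label{eq:quartic}
p(x)=x^4-6\wp(q)x^2+4\wp'(q)x+g_2-3\wp(q)^2,
\end{equation}
as one checks by expanding at $z=0$.

\begin{lemma}\label{lem:sheet}
For small $b$ and $\eps$, the solutions $p$ of~\eqref{eq:residue} and~\eqref{eq:horizontal} near a quartic~\eqref{eq:quartic} are parameterized real-analytically by $(q,b,\tau,\eps)$. Condition~\eqref{eq:vertical} takes the form $\cZ(q,b,\tau,\eps)=F$. The parameter $q$ can be chosen so that, for $\eps=0$ and $b=cx^2$,
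\[
\cZ=Z(q)+\wp'(q)c+O(|c|^2),\qquad a(f)=3\wp(q)-3\wp''(q)c+O(|c|^2).
\]
\end{lemma}

\begin{proof}
Monic quartics with simple roots have the following local coordinates: the two periods of $dz=dx/\sqrt p$, the difference $q$ between the two poles of $x(z)$, and $[p]_3$. At $b=0$ and $\eps=0$, our equations say that $[p]_3=0$ and that the periods are $1$ and $\tau$. So the Implicit Function Theorem applies. Define $\cZ$ by $\re\int_{\alpha_j}x\phi=-\re(\cZ\omega_j)$. At $b=0$ and $\eps=0$ we have
\[
\re\int_{\alpha_j}x\,dz=\re\big(\eta(\omega_j)q-\omega_j\zeta(q)\big)=-\re\big(Z(q)\omega_j\big),\qquad a(f)=[1/S]_{-2}=3\wp(q).
\]

For the first-order terms, note that $\sqrt p=x^2-3\wp+2\wp'x^{-1}-\wp''x^{-2}+\cdots$, with coefficients evaluated at $q$. The polynomial part of $x\sqrt p$ is $Q=p'/4+\wp'(q)$. Consider the variation $\dot\phi=c\,d(Q/\sqrt p)$. Dividing $Q'p-Qp'/2$ by $p$ with remainder shows that it comes from a variation of $U$ and of the monic quartic $p$. It changes $U/S$ by
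\[
cx^2(Q/\sqrt p)'=cx^2-3c\wp''(q)x^{-2}+O(x^{-3}).
\]
So it preserves~\eqref{eq:residue}, with $\dot b=cx^2$ and $a(\dot f)=-3c\wp''(q)$. It preserves~\eqref{eq:horizontal} because it is exact. Finally,
\[
\int_{\alpha_j}x\dot\phi=-c\int_{\alpha_j}Q\,dz=-c\wp'(q)\omega_j,
\]
so $\dot\cZ=c\wp'(q)$. We make $\dot q=0$ by subtracting from $q$ a multiple of $[b]_2$, with a factor depending on $q$ and $\tau$.
\end{proof}

Suppose that $Z(q)=F$ and that $H_q$ is invertible. Then we can solve $\cZ=F$ for $q$ and obtain $f=\Psi(b;\lambda,\eps)$. Put $\mathbf M=D_b\Psi(0;\lambda,0)K_0$. By Lemma~\ref{lem:sheet}, $a\circ \mathbf M=T\circ a$, where the \emph{transfer map} $T\colon\C\to\C$ is $Tz=\frac32\big(\wp'H_q^{-1}(\wp'\bar z)-\wp''\bar z\big)$. Explicitly,
\begin{equation}\label{eq:T}
Tz=\nu z+\sigma\bar z,\qquad
\nu=-\frac32\,\frac{\beta|\wp'|^2}{|u|^2-\beta^2},\qquad
\sigma=\frac32\Big(\frac{\bar u\,\wp'^2}{|u|^2-\beta^2}-\wp''\Big).
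\end{equation}
Since $\nu$ is real, $T$ is symmetric for $\langle z,z'\rangle=\re(z\bar z')$. Its eigenvalues are $\nu\pm|\sigma|$.

\subsection{Three letters}

The next lemma is proved in Appendix~\ref{app:hecke}. Its last item is needed only for even genus.

\begin{lemma}\label{lem:letters}
There is a parameter $\lambda_0=(\tau_0,F_0)$ at which $Z(q)=F_0$ has solutions $q_\sA,q_\sB,q_\sX$, with distinct values of $\wp$, such that the following hold.
\begin{enumerate}
\item $F_0\ne0$, and the only orthogonal symmetries of $\Z+\tau_0\Z$ are $\pm1$.
\item $H_q$ is invertible at $q_\sA$ and $q_\sB$. At $q_\sX$, its kernel is spanned by a unit vector $v$ with $\re(\wp'(q_\sX)v^3)\ne0$.
\item For both $\sA$ and $\sB$ we have $-|\sigma|<\nu<0$, and $\sigma_\sA/\sigma_\sB\notin\R$. The vector $d=3\wp(q_\sB)-3\wp(q_\sA)$ is not orthogonal to the dominant eigenvector $e_\sA$ of $T_\sA$.
\item The map $\lambda\mapsto(\sigma_\sA/\sigma_\sB,\ \nu_\sA/|\sigma_\sA|,\ \nu_\sB/|\sigma_\sB|)$ is a local diffeomorphism at $\lambda_0$.
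\item The following system has a non-degenerate solution $(z,z_-,z_+)$:
\begin{equation}\label{eq:handle}
\begin{gathered}
Z(z-z_-)+Z(-z-z_-)=Z(z_+-z)+Z(z_++z)=2F_0,\\
Z(2z)=Z(z-z_-)+Z(z-z_+).
\end{gathered}
\end{equation}
\end{enumerate}
\end{lemma}

By (3), the maps $T_\sA$ and $T_\sB$ are invertible, they have no common eigenvector, and their dominant eigenvalues are negative.

The letters $\sA$ and $\sB$ give maps $\Psi_\sA$ and $\Psi_\sB$. For the \emph{fold} $\sX$, write $q=q_\sX+(s+is')v$. At $q_\sX$ we have $\re(vH_qz)=0$ for all $z$, and $vH_q(iv)=-2i\beta$. So we can solve $\im(v(\cZ-F))=0$ for $s'$. This gives $f=\Psi_\sX(s,b;\lambda,\eps)$ and leaves one real equation $E(s,b;\lambda,\eps)=0$. We take for $E$ a constant multiple of $\re(v(\cZ-F))$ such that, at $(0,0;\lambda_0,0)$,
\begin{equation}\label{eq:fold}
E=\partial_sE=0,\qquad\partial_s^2E=2,\qquad a(\partial_s\Psi_\sX)=3e,\qquad D_bE\,K_0f=C_0\langle e,a(f)\rangle .
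\end{equation}
Here $e=\wp'(q_\sX)v\neq0$ and $C_0\ne0$. These formulas follow from Lemmas~\ref{lem:sheet} and~\ref{lem:letters}(2).

Let $-\mu(\lambda)$ be the local minimum of $s\mapsto E(s,0;\lambda,0)$. Then $\mu(\lambda_0)=0$, and $d\mu\ne0$ because $\partial_FE\ne0$.

\subsection{Stacks}

A \emph{configuration} is a bi-infinite word in $\sA,\sB,\sX$, together with a small number $s_k$ at each site $k$ that carries an $\sX$. For small $\eps$, the system
\begin{equation}\label{eq:system}
f_k=\Psi_k\big(\eps^2K_\eps(f_{k-1}+f_{k+1})\big),\qquad k\in\Z,
\end{equation}
is a contraction on the ball $\sup_k\|f_k\|\le1/5$. Here $\Psi_k$ is $\Psi_\sA$, $\Psi_\sB$ or $\Psi_\sX(s_k,\cdot)$. The solution depends smoothly on $(s,\lambda,\eps)$, with bounds independent of the word. It remains to solve
\[
E_k:=E(s_k,b_k;\lambda,\eps)=0\qquad\text{at every fold.}
\]
For a cyclic word $W$ of even length $N$, let $\cS_W$ be the set of $N$-periodic solutions $(s,\lambda,t)$ in a small open neighborhood of $(0,\lambda_0,0)$, with $t>0$.

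\begin{proposition}\label{prop:stack}
The neighborhood can be chosen independently of $W$ so that the following hold.
\begin{enumerate}
\item Each point of $\cS_W$ gives a TPMS of genus $N+1$. Its lattice is generated by $V_1$, $V_2$ and
\[
V_3=\sum_{k=1}^N\Big(\frac{\overline{q_k}}{2t}+O(1),\ 2\log\frac1t+O(1)\Big).
\]
\item The map $\cS_W\to\cM_{N+1}$ is continuous and open.
\item A similarity between two of these surfaces, possibly with different words, has linear part $I$ or $-I$. In the first case it shifts one word onto the other, and in the second case onto the reverse of the other. A translation that preserves a sheet lies in $\Z V_1+\Z V_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The formula $U_k=S_k(1+f_k+b_k)$ extends $U_k$ to $|x|\le1/t$, so Lemma~\ref{lem:recursion} applies. The form $dh/G$ has no zeros. Indeed, $U_k=1+O(\eps^2)$ and $P_k=O(\eps^2)$ on $|x|\le R$, and $|\rho_k^\pm-1|\le2/5$ on $R\le|x|\le1/t$. So we get a minimal immersion into $\R^3/(\Z V_1+\Z V_2)$.

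Integrating from the lower to the upper neck of $\Sigma_k$ gives the $k$-th term of $V_3$. Measure the height vertically from the plane of $V_1$ and $V_2$, whose slope is $O(t)$. On $\Sigma_k$, the height is then $h_k\pm\log^+|x|+O(1)$, where $h_{k+1}-h_k=2\log(1/t)+O(1)$. For fixed $C$, we have $\rho=1+O(\eps)$ on the collar $1/C\le|G|\le C$ of a neck. So this collar is smoothly close to a piece of a catenoid.

In the interior of a sheet, the projection to the horizontal torus is a local diffeomorphism. The two curves $|G|=\text{const}$ near the boundary project to convex curves, and the sheet lies locally outside them. Filling in the two convex disks gives a covering map between tori. It is an isomorphism on homology, hence a homeomorphism. So each sheet is a graph. By the height estimate, two different sheets can only meet in the collar of a common neck, and this collar is embedded. Thus the surface is embedded. Its quotient by $V_3$ is orientable since $N$ is even, and has Euler characteristic $-2N$.

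(2) Continuity is clear. Consider any TPMS close to one of our surfaces. The curves that correspond to the necks are still closed in $\R^3$. They are homologous, so they have the same flux. After a similarity close to the identity, this flux is $(0,0,2\pi)$ and the horizontal part of $V_1$ is real and positive. The lattice then determines nearby values of $(\lambda,t)$.

The Gauss map is close to the original one, so the new sheets are again double covers with four simple branch points. By Lemma~\ref{lem:recursion}, they satisfy~\eqref{eq:recursion}, with $p_k$ and $b_k$ close to the original ones. They also satisfy~\eqref{eq:residue}, \eqref{eq:horizontal} and~\eqref{eq:vertical}. By the uniqueness in the Implicit Function Theorem and in~\eqref{eq:system}, the surface comes from a nearby point of $\cS_W$.

(3) The normals at flat points are within $O(t)$ of the vertical, so the similarity almost preserves the vertical direction. It therefore maps each neck to a core curve of the collar of a neck. Comparing fluxes shows that it is an isometry that preserves the vertical direction exactly. Hence it maps sheets to sheets.

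In $\R^3$, the upper boundary curves of a sheet form a single orbit of $\Z V_1+\Z V_2$. So this is the full translation group of the sheet, and it is mapped to the corresponding group of the second surface. By Lemma~\ref{lem:letters}(1), the horizontal linear part is $\pm1$ and the two values of $t$ agree. The vertical part has the same sign, since otherwise $F$ would change sign. Finally, $\pm I$ preserves the branch values of each sheet, and $[p_k]_2\approx-6\wp(q_k)$ determines the letter.
\end{proof}

\section{Interaction between distant sheets}\label{sec:interaction}

\subsection{Transmission}

Let $\mathbf M_k$ be the operator $D_b\Psi_kK_0$ at $b=0$ and $\eps=0$. Similarly, let $\ell=D_bE\,K_0$ for a fold at site $0$.

\begin{lemma}\label{lem:transmission}
Suppose that two configurations have a fold at $0$, and agree at the sites $-n^-<k<n^+$. Let $\delta f$ be the difference of their solutions of~\eqref{eq:system}. Then their values of $E_0$ differ by $\Delta^++\Delta^-$, where
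\[
\Delta^\pm=\eps^{2n^\pm}\big(\ell+O(\eps)\big)\big(\mathbf M_{\pm1}+O(\eps)\big)\cdots\big(\mathbf M_{\pm(n^\pm-1)}+O(\eps)\big)\,\delta f_{\pm n^\pm}.
\]
In particular, $|\Delta^\pm|\le(C\eps^2)^{n^\pm}\|\delta f_{\pm n^\pm}\|$. If $n^\pm=\infty$, the term $\Delta^\pm$ is absent.
\end{lemma}

\begin{proof}
On the common interval, $\delta f_k=\eps^2\widetilde{\mathbf M}_k(\delta f_{k-1}+\delta f_{k+1})$, where $\widetilde{\mathbf M}_k=\mathbf M_k+O(\eps)$ is a mean of derivatives. Likewise, the values of $E_0$ differ by $\eps^2(\ell+O(\eps))(\delta f_{-1}+\delta f_1)$. Write $\delta f$ as the sum of two solutions of this linear recursion, each vanishing at one end of the interval. The one that vanishes at $-n^-$ satisfies $\delta f_k=\eps^2\mathbf S_k\,\delta f_{k+1}$, where
\[
\mathbf S_{-n^-}=0,\qquad \mathbf S_k=\big(1-\eps^4\widetilde{\mathbf M}_k\mathbf S_{k-1}\big)^{-1}\widetilde{\mathbf M}_k=\mathbf M_k+O(\eps).
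\]
For this solution $\delta f_{-1}=O(\eps^4)\delta f_1$, so it contributes $\Delta^+$. The other one contributes $\Delta^-$.
\end{proof}

For a word $w$ in $\sA$ and $\sB$, let $T_w$ be the product of its transfer maps. Reversing $w$ transposes $T_w$. We call $w$ \emph{proximal} if the eigenvalues of $T_w(\lambda_0)$ have different moduli. In that case, let $\varrho_w(\lambda)$ be the dominant eigenvalue, and let $\Pi_w$ be its spectral projection at $\lambda_0$.

Suppose that the letters read from the fold towards the site $\pm n^\pm$ form a word
\[
c_0w_1^{k_1}c_1\cdots w_p^{k_p}c_p
\]
in $\sA$ and $\sB$, with fixed words $c_i$ and fixed proximal words $w_i$. Let $k_i\to\infty$, $k_i\eps\to0$, $\lambda\to\lambda_0$ and $s_0\to0$. Then
\begin{equation}\label{eq:long}
\Delta^\pm=C_0\,\eps^{2n^\pm}\prod_i\varrho_{w_i}(\lambda)^{k_i}\Big(\big\langle e,\,T_{c_0}\Pi_{w_1}T_{c_1}\cdots\Pi_{w_p}T_{c_p}\,a(\delta f_{\pm n^\pm})\big\rangle+o(\|\delta f_{\pm n^\pm}\|)\Big).
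\end{equation}
Indeed, the product $\mathbf M_w$ factors through $a$, so $\|\mathbf M_w^k\|\le C|\varrho_w|^k$. Expanding a product of $k$ factors $\mathbf M_w+O(\eps)$ then gives $\mathbf M_w^k+O(k\eps|\varrho_w|^k)$. Now use $T_w^k/\varrho_w^k\to\Pi_w$ and~\eqref{eq:fold}.

We can always keep the main term of~\eqref{eq:long} from vanishing. Since $T_\sA$ and $T_\sB$ have no common eigenvector, a non-zero covector and a non-zero vector pair non-trivially after inserting $\sA$, $\sB$ or the empty word between them. We call such an insertion a \emph{connector}.

\subsection{Decay rates as coordinates}

For a proximal word $w$ of length $|w|$, put
\[
\chi_w=\frac{\log|\varrho_w|}{|w|},\qquad\psi_w=\chi_w-\chi_\sA .
\]
The decay rate along $w$ is $\log\eps^{-2}-\chi_w$ per letter. The next lemma says that the ratios of these rates detect all five parameters. The number $\xi$ in it stands for the relative variation of $\log\eps$.

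\begin{lemma}\label{lem:rates}
The linear forms $(\dot\lambda,\xi)\mapsto d\psi_w(\dot\lambda)-\xi\psi_w(\lambda_0)$ span the dual of $\R^4\times\R$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal D\psi:=d\psi(\dot\lambda)-\xi\psi(\lambda_0)$ vanishes for all $\psi=\psi_w$. Let $\alpha$ be the ratio of the eigenvalues of $T_\sA$, with $0<|\alpha|<1$. Let $\vartheta=\frac12\arg(\sigma_\sA/\sigma_\sB)$ be the angle between the dominant eigenvectors of $T_\sA$ and $T_\sB$, and let $\Theta=\tan^2\vartheta\in(0,\infty)$. For large $k$ and $l$, the word $\sA^k\sB^l$ is proximal. As $l\to\infty$,
\[
(k+l)\psi_{\sA^k\sB^l}-l\psi_\sB\ \longrightarrow\ \log(\cos^2\vartheta+\alpha^k\sin^2\vartheta)=\log(1+\alpha^k\Theta)-\log(1+\Theta)
\]
in $C^1$. Letting $k\to\infty$, we see that $\mathcal D$ annihilates both logarithms on the right. Dividing $\mathcal D\log(1+\alpha^k\Theta)=0$ by $\alpha^k$ gives
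\[
k\Theta\dot\alpha/\alpha+\dot\Theta-\xi\Theta=O(k|\alpha|^k).
\]
So $\dot\alpha=0$ and $\dot\Theta=\xi\Theta$. Then $\mathcal D\log(1+\Theta)=0$ reads $\xi\big(\frac{\Theta}{1+\Theta}-\log(1+\Theta)\big)=0$. Hence $\xi=0$ and $\dot\vartheta=0$.

Exchanging the roles of $k$ and $l$ shows that the eigenvalue ratio of $T_\sB$ is also stationary. So is $\psi_\sB=\log(\varrho_\sB/\varrho_\sA)$. Hence all quantities in Lemma~\ref{lem:letters}(4) are stationary, and $\dot\lambda=0$.
\end{proof}

\subsection{The H\'enon map}

Equally spaced folds will obey the H\'enon recursion
\begin{equation}\label{eq:henon}
y_{i-1}+y_i^2+y_{i+1}=m .
\end{equation}
An orbit is determined by $(y_0,y_1)$. We say that it \emph{escapes} if $|y_i|\to\infty$ in both directions. Once $|y_i|$ exceeds both $|y_{i-1}|$ and a constant depending on $m$, we have
\begin{equation}\label{eq:escape}
\tfrac12y_i^2\le|y_{i+1}|\le2y_i^2
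\end{equation}
for this and all later indices, also for nearby complex data. So escaping is an open condition. The functions $\cG_i^\pm=2^{-i}\log|y_{\pm i}|$ converge, with all derivatives, to positive analytic functions $\cG^\pm(y_0,y_1;m)$. These are the escape rates of~\cite{ho}.

The next lemma provides two folds that face each other. It is proved in Appendix~\ref{app:henon}.

\begin{lemma}\label{lem:henon}
There are a compact interval $I$ with an interior point $m_*$, closed disks $D_1,D_2\subset\R^2$, and numbers $\mathfrak g_1^\pm,\mathfrak g_2^\pm>0$ with the following properties. All orbits that start in $D_1\cup D_2$ with $m\in I$ escape. For $\iota=1,2$, the system
\begin{equation}\label{eq:green}
\cG^+=\mathfrak g_\iota^+,\qquad\cG^-=\mathfrak g^-_\iota,\qquad(y_0,y_1)\in D_\iota
\end{equation}
has no solution on $\partial D_\iota$ for $m\in I$, and has a non-degenerate solution for $m=m_*$. It has no solution for $\iota=1$ at the left end of $I$, and none for $\iota=2$ at the right end.
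\end{lemma}

\section{Existence proof}\label{sec:proof}

Everything now depends on one large number $L$. Put
\[
\eps^2=e^{-L(1+\xi)},\qquad r=e^{-L/3},\qquad n_1=L^2/r ,
\]
and let $n$ be an integer comparable to $Ln_1$, to be specified in Section~\ref{ssec:blocks}. Limits are taken as $L\to\infty$. They are uniform in all other variables, including the unspecified parts of a word.

By Lemma~\ref{lem:rates}, there are proximal words $w_1,\dots,w_4$ such that
\[
\theta_0=\mu(\lambda),\qquad\theta_j=\sum_{i=1}^j\big(d\psi_{w_i}(\lambda-\lambda_0)-\xi\psi_{w_i}(\lambda_0)\big),\quad1\le j\le4,
\]
are local coordinates near $(\lambda,\xi)=(\lambda_0,0)$. Here the differentials are taken at $\lambda_0$. We restrict the parameters to the box
\[
\mathfrak B=\{|\theta_j|\le r\text{ for }0\le j\le4\}.
\]
On this box, $\eps\sim e^{-L/2}$ and $t\sim e^{-L/4}$. In particular, $\eps=o(r)$, $n\eps\to0$ and $Lr=o(t)$.

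\subsection{Five walls}

Let $k_i=\lfloor n_1/|w_i|\rfloor$, and let $\bullet$ stand for a connector. Put
\[
\mathsf P_0=\bullet\,w_1^{k_1}\bullet\sA\bullet w_2^{k_2}\bullet\sA\bullet w_3^{k_3}\bullet\sA\bullet w_4^{k_4}\bullet\sA\,\bullet,\qquad\mathsf Q_0=\bullet .
\]
For $1\le j\le4$, we obtain $\mathsf P_j$ from $\mathsf P_0$ by replacing the $j$-th displayed $\sA$, and everything after it, by $\sB\,\bullet$. We also put $\mathsf Q_j=\mathsf Q_0\,\sA^{k_j'}\,\sB\,\bullet$, where $k'_j$ is an integer with
\begin{equation}\label{eq:kprime}
k_j'=jn_1-\frac{n_1\sum_{i\le j}\psi_{w_i}(\lambda_0)}{L-\chi_\sA(\lambda_0)}+O(1).
\end{equation}
The connectors are chosen from left to right, independently of $L$. We require that the covector accumulated in~\eqref{eq:long} does not vanish on the dominant eigenvector if a power follows, on $d$ if a displayed $\sA$ follows, and on $e_\sA$ at the end of the word.

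For $0\le j\le4$, let $W_j$ be the word of length $n-1$ that consists of $\mathsf P_j$, then a power of $\sA$, then the reverse of $\mathsf Q_j$. The central power occupies all but $o(n)$ of the letters.

Consider the periodic word $\cdots\sX W_j\sX W_j\cdots$, with the value $s$ at one fold and the value $s'$ at all other folds. Let $\varphi_j(s,s')$ be the value of $E$ at the first fold. Then $\varphi_j(s,s')=E(s,0;\lambda,0)+O(\eps)$ in $C^2$. So there is a unique small $\hat s_j$ with $\partial_s\varphi_j(\hat s_j,\hat s_j)=0$. It is continuous on $\mathfrak B$ and of size $O(r)$. With $\mu_j=-\varphi_j(\hat s_j,\hat s_j)$, we have
\begin{equation}\label{eq:parabola}
\varphi_j(s,\hat s_j)=-\mu_j+(1+o(1))(s-\hat s_j)^2\quad\text{for }s=o(1).
\end{equation}
The $j$-th wall is the set $\mu_j=0$.

By~\eqref{eq:fold} and~\eqref{eq:long}, a change of $s$ at an adjacent fold changes $E$ by $(1+o(1))\kappa_j$ times as much, where
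\[
\kappa_j=3C_0\,\eps^{2n}\langle e,T_{W_j}e\rangle,\qquad|\kappa_j|=e^{-(1+o(1))nL}.
\]
The constant is the same for the left and the right neighbor, since reversal transposes $T_{W_j}$. We put $m_j=\mu_j/\kappa_j^2$.

\begin{lemma}\label{lem:walls}
For suitable parities of the $k'_j$, the map $(m_0,\dots,m_4)\colon\mathfrak B\to\R^5$ sends no boundary point into $I^5$, and has degree $\pm1$ over $I^5$.
\end{lemma}

\begin{proof}
On the faces $\theta_0=\pm r$, we have $\mu_0=\pm r+O(\eps)$.

Let $j\ge1$. On each side of a fold, the periodic words number $j$ and $0$ first differ at a site where $\sA$ was replaced by $\sB$. At this site, $a(\delta f)=d+o(1)$. By~\eqref{eq:long},
\[
\varphi_j(s,\hat s_j)-\varphi_0(s,\hat s_0)=(1+o(1))\Delta_j^++(1+o(1))\Delta_j^-,
\]
where $\Delta_j^\pm$ do not depend on $s$, have constant signs on $\mathfrak B$, and satisfy
\begin{align*}
\log|\Delta_j^+|&=n_1\sum_{i\le j}\big(\chi_{w_i}(\lambda)-L(1+\xi)\big)+O(L),\\
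\log|\Delta_j^-|&=k'_j\big(\chi_\sA(\lambda)-L(1+\xi)\big)+O(L).
\end{align*}
Since $\varrho_\sA<0$, we can choose the parity of $k_j'$ so that the two signs are opposite. Inserting~\eqref{eq:kprime} gives
\[
\log\Big|\frac{\Delta_j^+}{\Delta_j^-}\Big|
=n_1\sum_{i\le j}\Big(\psi_{w_i}(\lambda)-\psi_{w_i}(\lambda_0)\frac{L(1+\xi)-\chi_\sA(\lambda)}{L-\chi_\sA(\lambda_0)}\Big)+O(L)
=n_1\big(\theta_j+o(r)\big).
\]
As $n_1r=L^2$, the term $\Delta_j^\pm$ dominates on the face $\theta_j=\pm r$.

Now $\mu_0-\mu_j$ is the difference of two minima. So it lies between the values of $\varphi_j(s,\hat s_j)-\varphi_0(s,\hat s_0)$ at $s=\hat s_j$ and at $s=\hat s_0$. It therefore has opposite signs on the two faces $\theta_j=\pm r$. Its modulus there is at least $e^{-Cn_1L}$, which is much larger than every $\kappa_i^2$.

Hence the $m_i$ cannot all lie in $I$ at a boundary point. Moreover, the signs on the faces do not change if each $\mu_i$ is replaced by $\mu_i-m_*\kappa_i^2=\kappa_i^2(m_i-m_*)$. A map of a box whose $j$-th component has opposite signs on the $j$-th pair of faces has degree $\pm1$. This proves the last claim.
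\end{proof}

\subsection{Ten blocks}\label{ssec:blocks}

Choose a constant $n_0>0$ such that none of the four numbers $\mathfrak g_\iota^\pm/n_0$ is a power of $2$. We can then write
\[
\mathfrak g_\iota^\pm=2^{-i_\iota^\pm}n_0\,(1-\gamma_\iota^\pm/2),\qquad i_\iota^\pm\in\Z,\quad0<\gamma_\iota^\pm<1 .
\]
Take an integer $J$ with $2^J$ comparable to $L^2n_1$. Put $n=\lfloor n_02^J/L\rfloor$ and $J_\iota^\pm=J+i_\iota^\pm$, so that
\begin{equation}\label{eq:target}
2^{-J_\iota^\pm}(1-\gamma_\iota^\pm/2)\,nL\longrightarrow\mathfrak g_\iota^\pm .
\end{equation}

For each $0\le j\le4$ and $\iota\in\{1,2\}$, we define a finite word, called a \emph{block}. We drop the index $\iota$. In the periodic word $\cdots\sX W_j\sX W_j\cdots$, number the folds by $i\in\Z$. Keep the folds with $-J^-\le i\le J^+$ and the letters between them. Also keep the next $l^\pm=\gamma^\pm n+O(1)$ letters on the right and on the left. The two outermost letters lie in central powers of $\sA$. Replace both of them by $\sB$.

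At the $i$-th fold of the block, we use the variable $y_i$ and the function $\mathcal E_i$ given by
\[
s=\hat s_j+\kappa_jy_i,\qquad\mathcal E_i=E/\kappa_j^2 .
\]
We assume $|y_i|\le Y:=e^{(1-\gamma/4)nL}$, where $\gamma$ is the least of the four $\gamma_\iota^\pm$.

\begin{lemma}\label{lem:block}
For suitable parities of $l^\pm$, the following holds in every configuration that contains the block, whenever $m=m_j\in I$:
\begin{equation}\label{eq:approx}
\begin{aligned}
\mathcal E_i&=(1+o(1))y_{i-1}+(1+o(1))y_i^2+(1+o(1))y_{i+1}-m+\epsilon_i,\qquad-J^-<i<J^+,\\
\mathcal E_{\pm J^\pm}&=(1+o(1))y_{\pm J^\pm}^2-e^{(2-\gamma^\pm+o(1))nL}.
\end{aligned}
\end{equation}
Here $|\epsilon_i|\le e^{(1-\gamma^\pm+o(1))nL}$ for $i=\pm(J^\pm-1)$, and $\epsilon_i=o(1)$ for all other $i$.
\end{lemma}

\begin{proof}
First consider the periodic word, with the given $y_i$ for $-J^-\le i\le J^+$ and with $y_i=0$ otherwise. Fix $i$, and set to zero all variables except $y_{i-1},y_i,y_{i+1}$. By Lemma~\ref{lem:transmission}, this changes $E$ at the $i$-th fold by $O\big((C\eps^2)^{2n}|\kappa_j|Y\big)=o(\kappa_j^2)$. Next set $y_{i-1}$ and $y_{i+1}$ to zero, one at a time, and use~\eqref{eq:parabola}. This gives the first line of~\eqref{eq:approx} for all $i$, with $\epsilon_i=o(1)$.

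The actual configuration first differs from this one at the two outermost letters of the block. Consider the one on the right. By Lemma~\ref{lem:transmission}, its effect on $\mathcal E_i$ is at most $(C\eps^2)^{(J^+-i)n+l^+}/\kappa_j^2$. This gives the bounds on $\epsilon_i$. For $i=J^+$, formula~\eqref{eq:long} applies, and its main term is non-zero because $\langle e_\sA,d\rangle\ne0$. So the effect is $\pm e^{(2-\gamma^++o(1))nL}$, and it absorbs the remaining terms, which are $O(Y)$. As $\varrho_\sA<0$, the parity of $l^+$ can be chosen to make it negative. The left end is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:limit}
Consider zeros of any systems of the form~\eqref{eq:approx}, with $m\in I$ and $(y_0,y_1)\in D_\iota$. For large $L$ they satisfy $\max_i|y_i|<Y$. Every limit point of $(y_0,y_1,m)$ as $L\to\infty$ solves~\eqref{eq:green}.
\end{lemma}

\begin{proof}
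The last equation gives $\log|y_{J^+}|=(1-\gamma^+/2+o(1))nL$. So $|y_{J^+}|<Y$ and $\epsilon_{J^+-1}=o(|y_{J^+}|)$. Pass to a subsequence along which $(y_0,y_1,m)$ converges. Then each fixed $y_i$ converges, and the limits form an escaping orbit of~\eqref{eq:henon}. By induction,~\eqref{eq:escape} holds for $i_0\le i<J^+$, where $i_0$ is fixed. So $|y_i|$ increases in this range, and
\[
\big|2^{-i}\log|y_i|-2^{-J^+}\log|y_{J^+}|\big|\le2^{-i}.
\]
Let $L\to\infty$ and then $i\to\infty$. By~\eqref{eq:target}, the limit orbit has $\cG^+=\mathfrak g_\iota^+$. The same argument applies on the left.
\end{proof}

\begin{proposition}\label{prop:trap}
Let $L$ be large. Let $W$ be any cyclic word of even length that consists of the ten blocks and any number of further letters $\sA$ and $\sB$. Then $\cS_W$ has a non-empty subset $\cK_W$ that is compact and open, and whose parameters lie in $\mathfrak B$.
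\end{proposition}

\begin{proof}
Let $\cK_W$ be the set of solutions such that
\[
(\lambda,\xi)\in\mathfrak B,\qquad m_j\in I\text{ for all }j,\qquad(y_0,y_1)\in D_\iota\text{ and }|y_i|\le Y\text{ in every block}.
\]
This set is compact. To see that it is open in $\cS_W$, we check that none of its points is on the boundary of one of these conditions. For $\partial\mathfrak B$, this is Lemma~\ref{lem:walls}. For $\partial D_\iota$ and $|y_i|=Y$, it follows from Lemmas~\ref{lem:henon} and~\ref{lem:limit}. By the same two lemmas, the block $(j,1)$ keeps $m_j$ away from the left end of $I$, and the block $(j,2)$ keeps it away from the right end.

It remains to find one solution. Let $D_\iota'\subset D_\iota$ be a small disk around a non-degenerate solution of~\eqref{eq:green} at $m=m_*$, containing no other solution. Consider the product domain defined by $\mathfrak B$, the disks $D'_\iota$ and the bounds $|y_i|\le Y$. On this domain, consider the equations
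\[
m_j=m_*\quad(0\le j\le4),\qquad\mathcal E_i=0\quad\text{in every block}.
\]
Keep the first five equations. Deform the others linearly into~\eqref{eq:henon} with $m=m_*$, together with the end conditions $y_{\pm J^\pm}^2=\exp(2^{J^\pm+1}\mathfrak g^\pm_\iota)$. Wherever all $m_j$ equal $m_*$, the intermediate systems have the form~\eqref{eq:approx}. So by Lemmas~\ref{lem:walls} and~\ref{lem:limit}, there are no zeros on the boundary of the domain during the deformation.

The final system is a product. Its first factor has degree $\pm1$ by Lemma~\ref{lem:walls}. Solving the recursion reduces each other factor to $\cG^\pm_{J^\pm}=\mathfrak g_\iota^\pm$ on $D_\iota'$. By $C^1$ convergence, this has exactly one solution, which is non-degenerate. So the total degree is $\pm1$, and $\cK_W\ne\emptyset$.
\end{proof}

\subsection{Odd genus}\label{ssec:odd}

We now prove Theorem~\ref{thm:main} for odd $g$. Fix a large $L$, and concatenate the ten blocks into a word $W_*$ of length $N_*$. After inserting a letter $\sA$ between two blocks if necessary, the part of $W_*$ from its first to its last fold is not a palindrome. Consider the cyclic words
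\[
W=W_*\,\sA^{N_*}\,w,\qquad w\in\{\sA,\sB\}^{g-1-2N_*}.
\]
Each of them has a unique longest stretch without folds. So no non-trivial shift preserves $W$, different $w$ give different cyclic words, and none of these words is the reverse of itself or of another one.

By Propositions~\ref{prop:trap} and~\ref{prop:stack}(2), the image of $\cK_W$ in $\cM_g$ is non-empty, compact and open. It is therefore a union of compact connected components. By Proposition~\ref{prop:stack}(3), these images are pairwise disjoint, their surfaces have no symmetries besides $\Lambda$, and no image contains a surface together with its mirror image. This gives at least $2^{g-1-2N_*}$ components.

Finally, compare two surfaces from the same $\cK_W$, and let $N=g-1$. Their values of $\lambda$, $q_k$ and $\log t$ differ by $O(Lr)=o(t)$. So their vectors $V_1$ and $V_2$ differ by $o(1)$, and their vectors $V_3$ differ by $O(N)$. The linear map between the two bases thus differs from the identity by $o(t)$ on the plane of $V_1$ and $V_2$. The vector $V_3$ has length $O(N/t)$, and its distance from this plane is at least $N\log(1/t)$. Hence the linear map is within $O(1/L)$ of the identity. This is less than $\delta$ if $L$ was chosen large enough.

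\subsection{Even genus}

To gain one handle, we insert after $w$ two special sheets that are joined to each other by two necks. We must show that this pair can be included in~\eqref{eq:system}.

Each special sheet is the part $|x|\le1/t$ of a torus with a flat coordinate $z$, where $x$ is an elliptic function with three simple poles. Up to translations in $z$, these data have seven complex parameters. The outer necks are as before. On the two inner necks, the closing and matching conditions read
\[
\rho=\mathfrak a_i+\mathfrak b_i/x-\eps\,\overline{\mathfrak b_i}\,x+f+f'^*,\qquad(\mathfrak a_1,\mathfrak b_1)=(\mathfrak a,\mathfrak b),\quad(\mathfrak a_2,\mathfrak b_2)=(1-\mathfrak a,-\mathfrak b).
\]
Here $\mathfrak a\in\R$ and $\mathfrak b\in\C$, and $f,f'\in\cF$ belong to the two sides of the neck.

Near the poles, the form $\phi=t\,dh/G$ equals $\pm\rho\,dx/x^2$. So the positive powers of $x$ in the three functions $\rho$ prescribe its principal parts. The residues add up to zero. Hence there is a unique such $\phi$ for which $\phi-dz$ has zero period along $\alpha_1$; this last condition only fixes the scale of $z$. The form $\phi$ depends analytically on the data, and determines the three outgoing functions $f$. The incoming functions enter only through $f'^*=2\eps^2K_\eps f'$.

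On each special sheet, we impose~\eqref{eq:horizontal}, \eqref{eq:vertical}, and the values of $[\rho]_0$ and $[\rho]_{-1}$ at two of the necks. The values at the third neck then follow from Stokes' Theorem applied to $x\phi$ and $x^2\phi$. These are $14$ real equations for each sheet. Three more equations ask that the loop through the two inner necks is closed. They balance the three real unknowns $(\mathfrak a,\mathfrak b)$.

Integrate termwise over $R\le|x|\le1/t$. The vertical period of the loop is $2(2\mathfrak a-1)\log(1/t)$ plus an analytic function, and we divide it by $\log(1/t)$. We multiply the horizontal period by $t$. All equations are then real-analytic in the unknowns and in $t$, $t^2\log t$ and $1/\log t$, regarded as three independent variables.

When these three variables vanish, $\phi=dz$, and the equations can be solved in turn. The lattices are $\Z+\tau\Z$, and $\mathfrak a=1/2$. The inner poles have the same difference on both tori, so we place them at $\pm z$. If the outer poles are $z_-$ and $z_+$, the two functions $x$ are
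\[
Z(\cdot-z_-)-\tfrac12Z(\cdot-z)-\tfrac12Z(\cdot+z)-F,\qquad
\tfrac12Z(\cdot-z)+\tfrac12Z(\cdot+z)-Z(\cdot-z_+)-F .
\]
The remaining equations say that their constant Laurent coefficients vanish at $z_-$ and $z_+$, and are both equal to $\mathfrak b$ at $z$. At $\lambda_0$, this is system~\eqref{eq:handle}. By Lemma~\ref{lem:letters}(5), the Implicit Function Theorem gives a locally unique solution for small $t$. We take $R$ so large that the outgoing functions have norm less than $1/10$. They are Lipschitz in the incoming ones with constant $O(\eps^2)$. So~\eqref{eq:system}, enlarged by these six functions, is still a contraction.

The proof of Proposition~\ref{prop:stack} carries over with three small changes.
\begin{itemize}
\item In (1), the inner collars are close to catenoids of waist radius $1/2$. They are disjoint because their distance is of order $1/t$. Their heights agree up to $O(1)$ because $(2\mathfrak a-1)\log t=O(1)$.
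\item In (2), the fluxes of the inner necks of a nearby surface determine $(\mathfrak a,\mathfrak b)$. Attaching three disks to a special sheet, regarded as a triple cover, recovers the torus and the function $x$.
\item In (3), we compare the necks of largest flux. The special sheets are recognized by their necks of smaller flux.
\end{itemize}
Proposition~\ref{prop:trap} only uses~\eqref{eq:system} inside the blocks, so it is unaffected. A stack of $N$ sheets now has genus $N+2$. The special pair adds $O(1/t)$ to $V_3$, which is harmless because $N\ge n\gg1/t$. The argument of Section~\ref{ssec:odd} thus gives $2^{g-4-2N_*}$ components for even $g$. This completes the proof of Theorem~\ref{thm:main}, with $g_0=2N_*+4$.\qed

\section{Discussion}\label{sec:discuss}

\subsection{Small genus}

We have not estimated $g_0$, and the value given by the proof is certainly enormous. Our result does not bear on the connectedness conjecture of~\cite{cw1} in genus three. It would be interesting to know the smallest genus for which $\cM_g$ is disconnected.

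\subsection{Shape of the components}

Two folds that face each other produce a circle of solutions over an interval of $m_j$. So we expect that $\cK_W$ is a smooth 5-torus. Our argument by degree does not prove this.

\subsection{Sublattices}

In $\cM_g$, the lattice varies continuously with the surface. One could allow more deformations by first passing to an arbitrary sublattice. We do not know whether any two TPMSs can be joined in this weaker sense.

\appendix

\section{Asymptotic behavior of the Hecke form}\label{app:hecke}

\begin{proof}[Proof of Lemma~\ref{lem:letters}]
We start at $F=0$, where the three half-periods solve $Z(q)=0$. We take $q_\sA=1/2$ and $q_\sB=(1+\tau)/2$, and will find $q_\sX$ near $\tau/2$. Let $\mathfrak q=e^{i\pi\tau}$ and $\mathfrak z=8\pi^2\mathfrak q/\beta$. As $\im\tau\to\infty$, we have $\mathfrak z\to0$ and $\mathfrak q=o(|\mathfrak z|)$. The Fourier expansion of $\wp$ gives
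\begin{align*}
u(1/2)&=\pi^2-\beta+O(\mathfrak q^2),&\wp''(1/2)&=2\pi^4+O(\mathfrak q^2),\\
u(\tau/2)&=-\beta\big(1+\mathfrak z+O(\mathfrak z\mathfrak q)\big),&\wp''(\tau/2)&=32\pi^4\mathfrak q\,(1+O(\mathfrak q)).
\end{align*}
The values at $(1+\tau)/2$ are obtained by changing the sign of $\mathfrak q$. In particular,
\[
|u(\tau/2)|^2/\beta^2-1=2\re\mathfrak z+(1+o(1))|\mathfrak z|^2 .
\]

Fix a large value of $\im\tau$. As a function of $\re\tau$, the last expression has a simple zero $\tau_*$ with $\re\tau_*$ close to $1/2$. At this zero, $\re\mathfrak z=-(\frac12+o(1))|\mathfrak z|^2$. We record the following facts at $(\tau_*,0)$.
\begin{itemize}
\item We have $\re\tau_*\ne1/2$, so the lattice is neither rectangular nor rhombic.
\item We have $|u(q_\sA)|>\beta$ and $|u(q_\sB)|^2/\beta^2-1=(2+o(1))|\mathfrak z|^2>0$.
\item The kernel of $H_{\tau/2}$ is spanned by $v_*$ with $v_*^2=-\beta/u=1-\mathfrak z+o(|\mathfrak z|)$. So $c_*:=\re(\wp''(\tau/2)v_*^4)$ is a positive multiple of $\re(\mathfrak z-2\mathfrak z^2)+o(|\mathfrak z|^2)=(\frac32+o(1))|\mathfrak z|^2$. Hence $c_*\ne0$.
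\item The ratio $\sigma_\sA/\sigma_\sB=-(1+O(\mathfrak q))/(16\mathfrak q)$ is not real. For $F=0$ it is holomorphic in $\tau$, with non-zero derivative.
\item Since $\sigma_\sA\approx-3\pi^4$, the eigenvector of $T_\sA$ for the eigenvalue $\nu-|\sigma|$ is almost real. So is $d\approx-3\pi^2$.
\end{itemize}

\medskip

For (5), take $z_\pm=0$. The first two equations of~\eqref{eq:handle} hold since $Z$ is odd. The last one becomes $\wp''(z)/2\wp'(z)=0$, by the duplication formula for $\zeta$. We take $\wp(z)=\sqrt{g_2/12}\approx\pi^2/3$. The Jacobian is block triangular. Its diagonal blocks are $2H_z$, $-2H_z$ and multiplication by $6\wp(z)$. They are invertible because $u(z)\approx2\pi^2/3$ is larger than $\beta$.

\medskip

Now let $F$ be small. The solutions $q_\sA$ and $q_\sB$ move by $-H^{-1}F+O(|F|^3)$, where $H$ is taken at the half-period. By~\eqref{eq:T}, each $\sigma$ changes by $O(|F|^2)$, and
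\[
\nu/|\sigma|=-N_\tau(F)+O(|F|^4).
\]
Here $N_\tau(F)$ is a positive multiple of $|H^{-1}F|^2$, hence of
\[
|F|^2-\frac{2\beta}{|u|^2+\beta^2}\re(\bar uF^2).
\]
The number $2\beta|u|/(|u|^2+\beta^2)$ is close to $0$ for $\sA$ and close to $1$ for $\sB$. So the two forms $N_\tau$ are not proportional. Consequently, the Jacobian determinant of the map in (4) is $\mathcal J_\tau(F)+O(|F|^4)$, where $\mathcal J_{\tau_*}$ is a non-zero quadratic form. Choose a real $k$ with $\mathcal J_{\tau_*}(\bar v_*(1+ik))\ne0$.

\medskip

It remains to find a fold with $F$ in this direction. Write $q=\tau/2+(s+is')v_*$, and consider the equations
\[
\im(v_*Z(q))=k\re(v_*Z(q)),\qquad|u(q)|=\beta .
\]
At $q=\tau_*/2$, their Jacobian with respect to $(s',\re\tau)$ is diagonal and invertible. So we can solve for these variables in terms of $s$. As $Z$ is odd about $\tau/2$ and $Hv_*=0$, we get $s'=O(s^3)$ and $\tau=\tau_*+O(s^2)$. The second equation gives $\re(u(\tau/2)v_*^2)+\beta=-c_*s^2/2+O(s^4)$. Therefore
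\[
\re(v_*Z(q))=-s\big(\re(u(\tau/2)v_*^2)+\beta\big)-\frac{c_*s^3}6+O(s^5)=\frac{c_*s^3}3+O(s^5).
\]
Moreover, the kernel vector is $v=v_*+O(s^2)$, so $\re(\wp'(q)v^3)=c_*s+O(s^3)$.

For small $s\ne0$, take $q_\sX=q$ and $\lambda_0=(\tau,Z(q))$. Then $F_0$ is a small non-zero real multiple of $\bar v_*(1+ik)$, and all five properties hold.
\end{proof}

\section{Opposite folds of the H\'enon map}\label{app:henon}

\begin{proof}[Proof of Lemma~\ref{lem:henon}]
Suppose that an escaping orbit carries a non-zero bounded solution of
\begin{equation}\label{eq:jacobi}
z_{i-1}+2y_iz_i+z_{i+1}=0 .
\end{equation}
For large $i$, we then have $z_i/z_{i-1}=-(1+O(1/y_i))/2y_i$ and $y_{i+1}/y_i=-y_i(1+O(1/y_i))$. So $2^iy_iz_{i-1}$ tends to a limit $c_+\ne0$. Define $c_-$ in the same way at the other end. Put
\[
\Gamma=c_+\cG^++c_-\cG^-,\qquad S_1=\sum z_i,\qquad S_3=\sum z_i^3 .
\]

Any variation of the orbit satisfies $\dot y_{i-1}+2y_i\dot y_i+\dot y_{i+1}=\dot m$. Multiply this by $z_i$ and sum over $|i|<k$. The boundary term on the right is $z_{k-1}\dot y_k-z_k\dot y_{k-1}$. It tends to $c_+\dot\cG^+$, because $\dot y_k=2^ky_k\dot\cG^+_k$. Hence $d\Gamma=S_1\,dm$ at the given orbit. If $\dot m=0$, the boundary term does not depend on $k$, so $c_+\dot\cG^+=z_0\dot y_1-z_1\dot y_0$. Thus the level curve of $\cG^+$ is smooth and tangent to $(z_0,z_1)$.

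The second variation in this direction satisfies $\ddot y_{i-1}+2y_i\ddot y_i+\ddot y_{i+1}=-2z_i^2$. The same summation gives $\ddot\Gamma=-2S_3$. If $S_3\ne0$, the Morse Lemma provides a coordinate $s$ on the level curve of $\cG^+$, depending on $m$, in which
\begin{equation}\label{eq:morse}
\Gamma=\Gamma_*(m)-S_3s^2 .
\end{equation}
At the given value of $m$, we have $\Gamma_*'=S_1$.

\medskip

We now find two such orbits, for the same large $m=m_*$, with opposite signs of $S_1S_3$. Let $\varkappa\in[1/2,1]$. For $(y_0,y_3)\in[-1,1]^2$, solve
\[
y_1=\sqrt{m-y_0-y_2},\qquad y_2=-\sqrt{m-y_1-y_3}
\]
by contraction. This defines an orbit with $y_1=\sqrt m+O(1)$ and $y_2=-\sqrt m+O(1)$. Both $y_{-1}$ and $y_4$ equal $m+O(\sqrt m)$, and the orbit escapes monotonically from there on.

By diagonal dominance, there is a unique bounded sequence with $z_0=1$ and $z_3=-\varkappa$ that solves~\eqref{eq:jacobi} for $i\ne0,3$. It depends continuously on $(y_0,y_3)$, and
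\[
z_1=-\frac1{2\sqrt m}+O(1/m),\qquad z_2=-\frac\varkappa{2\sqrt m}+O(1/m),\qquad\sum_{i\notin\{0,1,2,3\}}|z_i|=O(1/m).
\]
The two remaining equations are $y_0=-(z_{-1}+z_1)/2$ and $y_3=(z_2+z_4)/2\varkappa$. They have a solution in $[-1,1]^2$ by Brouwer's Theorem. For this solution,
\[
S_1=1-\varkappa-\frac{1+\varkappa}{2\sqrt m}+O(1/m),\qquad S_3=1-\varkappa^3+O(m^{-3/2}).
\]
For $\varkappa=1/2$, both sums are positive; this is the orbit for $\iota=1$. For $\varkappa=1-1/(2\sqrt m)$, we have $S_1<0<S_3$; this is the orbit for $\iota=2$.

\medskip

Let $D_\iota$ be a small disk around the initial point of the orbit, and let $\mathfrak g_\iota^+$ be its value of $\cG^+$. Take $I=[m_*-2\epsilon,m_*+2\epsilon]$. Choose $\mathfrak g_\iota^-$ so that~\eqref{eq:green} prescribes $\Gamma=\Gamma_*(m_*-\epsilon)$ for $\iota=1$, and $\Gamma=\Gamma_*(m_*+\epsilon)$ for $\iota=2$. By~\eqref{eq:morse}, the first system is solvable in $I$ exactly for $m\ge m_*-\epsilon$, and the second exactly for $m\le m_*+\epsilon$. The solutions at $m_*$ are non-degenerate. For small $\epsilon$, all solutions lie in the interior of $D_\iota$.
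\end{proof}

\end{document}
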